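# Diffusion limit for the fluctuating Boltzmann equation away from equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the fluctuating hydrodynamics of Landau and Lifshitz from the collision noise of the hard-sphere Boltzmann equation, in the diffusive scaling and away from equilibrium. For large deviations, we prove that the kinetic action converges to the action of the nonlinear Navier–Stokes–Fourier system with thermal noise. Compactness and the sharp lower bound hold on any time interval, with no smallness or regularity assumption. The bound is attained on all $L^4$ paths, which gives full $\Gamma$-convergence for planar flows. For Gaussian fluctuations around a smooth flow, we prove convergence in mean square to the linearized Landau–Lifshitz equations.

## 1 Introduction

This work is about the noise that a fluid equation inherits from a kinetic equation. Without noise, the programme of [BGL] led to the theorem of Golse and Saint-Raymond [GS04, GS09]: DiPerna–Lions solutions of the Boltzmann equation converge to Leray solutions of the Navier–Stokes equations. Debussche and Vovelle [DV12] began the study of diffusion limits with noise, using the perturbed test functions of [PSV]. Rakotonirina-Ricquebourg [RR] removed their boundedness assumption on the driving process, and random forces are treated in [DV21]. In these three papers the collision operator is linear, and the noise is an external field that is smooth in space.

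A gas also has a noise of its own, because its collisions occur at random. We keep the diffusive scaling of [RR] and consider
$$\partial_tG+\frac1\epsilon\,v\cdot\nabla_xG=\frac1{\epsilon^2}\,[q'-q],\qquad x\in\mathbb T^3,\ v\in\mathbb R^3.\tag{1.1}$$
Here $MG$ is the density of particles, $M$ is the standard Maxwellian, and $q$ is the rate at which pairs of velocities collide. The bracket integrates over collision partners. The typical rate $q=GG_*$ gives the Boltzmann equation. In a finite gas, $q$ fluctuates about this value like a Poisson process. Small fluctuations are described by the fluctuating Boltzmann equation [BZ, Sp], and large ones by an action functional [Re, Bo].

At the fluid level, Landau and Lifshitz [LL] postulated a random stress $S$ and a random heat flux $J$. In the incompressible regime their equations are
$$\begin{aligned}\partial_tu+\mathbb P\operatorname{div}(u\otimes u)-\nu\Delta u&=-\mathbb P\operatorname{div}S,\qquad\operatorname{div}u=0,\\ \partial_t\theta+\operatorname{div}(u\theta)-\kappa\Delta\theta&=-\tfrac25\operatorname{div}J,\end{aligned}\tag{1.2}$$
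where $\mathbb P$ is the Leray projector. Up to the noise intensity, $S$ and $J$ are independent space-time white noises with covariances
$$2\nu\left(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\right)\quad\text{and}\quad5\kappa\,\delta_{ij}.\tag{1.3}$$

We prove that the kinetic noise produces exactly (1.2)–(1.3). Theorem 2.1 treats large deviations, where the full nonlinearity is visible. The Golse–Saint-Raymond theorem is its zero-action case. Theorem 2.3 treats Gaussian fluctuations around a flow.

Both kinetic descriptions were derived from hard spheres for short times in [BGSS23]. The preprint [OA] extends the Gaussian one to the lifespan of regular solutions. The fluid limit of Gaussian fluctuations is proved at global equilibrium in [BGSS24], and a variational diffusion limit for the *linear* Boltzmann equation is proved in [BBB]. The fluid action, without temperature, was obtained for lattice gases by Quastel and Yau [QY], and for regularized Landau–Lifshitz equations by Gess, Heydecker and Wu [GHW]. For the nonlinear Boltzmann equation, the passage to fluctuating hydrodynamics has been studied formally [Fe] and is part of the programme of [Wu]. We know of no earlier proof away from equilibrium. Our theorems start from the kinetic level, and we do not claim a long-time large deviation principle for particles.

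Section 2 states the results, and Section 3 collects preliminary estimates. Section 4 proves compactness and Section 5 identifies the limit points. Section 6 constructs optimal kinetic paths. Section 7 treats Gaussian fluctuations.

## 2 Assumptions and main results

The torus has unit volume, and $D=(0,T)\times\mathbb T^3$. For $\omega\in S^2$, put
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v'_*=v_*+((v-v_*)\cdot\omega)\omega,\qquad b=|(v-v_*)\cdot\omega|.$$
The finite measure $d\mu=bMM_*\,dv\,dv_*\,d\omega$ is invariant under the exchange of $v$ and $v_*$, and under the collision map $(v,v_*)\mapsto(v',v_*')$. A prime denotes composition with the collision map. We write
$$\langle f\rangle=\int fM\,dv,\qquad[k]=\int k\,bM_*\,dv_*d\omega,\qquad\langle\!\langle k\rangle\!\rangle=\int k\,d\mu,\qquad\overline\nabla f=f'+f'_*-f-f_*.$$
The norms of $L^p(Mdv)$ and $L^2(\mu)$ are $|\cdot|_p$ and $\|\cdot\|_\mu$, and $|f|_\sharp^2=\langle(1+|v|)f^2\rangle$.

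The linearized collision operator is $Lf=-[\overline\nabla f]$. Its kernel is spanned by $1,v,|v|^2$. Let $\Pi$ be the orthogonal projection onto this kernel, and let $f^\perp=f-\Pi f$. It is classical [CIP] that
$$\langle fLg\rangle=\tfrac14\langle\!\langle\overline\nabla f\,\overline\nabla g\rangle\!\rangle,\qquad c|f^\perp|_\sharp\le\|\overline\nabla f\|_\mu\le C|f^\perp|_\sharp.\tag{2.1}$$
Set $e=\frac12(|v|^2-5)$, $A=v\otimes v-\frac13|v|^2I$ and $B=ev$. Let $\hat A,\hat B\perp\ker L$ solve $L\hat A=A$ and $L\hat B=B$. By isotropy, $\langle\hat A\otimes B\rangle=0$ and
$$\langle\hat A_{ij}A_{kl}\rangle=\nu\left(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\right),\qquad\langle\hat B_iB_j\rangle=\tfrac52\kappa\,\delta_{ij}.\tag{2.2}$$
These identities define the constants $\nu,\kappa>0$.

### 2.1 The kinetic and fluid actions

Let $h(z)=z\log z-z+1$, and set
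$$H(G)=\int_{\mathbb T^3}\langle h(G)\rangle\,dx,\qquad\operatorname{Ent}_t(q|p)=\int_0^t\!\!\int_{\mathbb T^3}\langle\!\langle p\,h(q/p)\rangle\!\rangle\,dx\,ds.$$

**Definition 1.** An *admissible path* is a pair $(G,q)$, with $0\le G\in C([0,T];L^1(Mdv\,dx))$ and $q\ge0$ symmetric in $(v,v_*)$, that has the following properties.

(a) $H(G(0))$ and $\operatorname{Ent}_T(q|GG_*)$ are finite, and for all $t\le T$,
$$H(G(t))+\frac1{2\epsilon^2}\operatorname{Ent}_t(q|G'G'_*)\le H(G(0))+\frac1{2\epsilon^2}\operatorname{Ent}_t(q|GG_*).\tag{2.3}$$

(b) For every $\beta\in C^1([0,\infty))$ with compactly supported derivative, $(\partial_t+\epsilon^{-1}v\cdot\nabla_x)\beta(G)=\epsilon^{-2}\beta'(G)[q'-q]$ in the sense of distributions.

For a regular solution of (1.1), the entropy has derivative $\frac1{2\epsilon^2}\int\langle\!\langle q\,\overline\nabla\log G\rangle\!\rangle dx$, so (2.3) is an equality. The solutions of DiPerna and Lions [DL], with $q=GG_*$, are also admissible. The rescaled action is
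$$\mathcal I_\epsilon=\frac{H(G(0))}{\epsilon^2}+\mathcal J_\epsilon,\qquad\mathcal J_\epsilon=\frac{\operatorname{Ent}_T(q|GG_*)}{2\epsilon^4}.$$
Kinetic theory assigns to a path of $N$ particles started from equilibrium the probability $\exp(-N\epsilon^2\mathcal I_\epsilon)$.

We observe the velocity and the temperature,
$$Y[G]=\Big(\frac1\epsilon\mathbb P\langle vG\rangle,\ \frac2{5\epsilon}\langle e(G-1)\rangle\Big).$$
They belong to the space $\mathcal X$ of bounded maps from $[0,T]$ to $H^{-2}(\mathbb T^3)$, with the uniform norm.

Let $Y=(u,\theta)\in L^2(0,T;H^1)$ be weakly continuous in $L^2$, with $\operatorname{div}u=0$. Define
$$\mathcal J(Y)=\inf\int_D\frac{|S|^2}{8\nu}+\frac{|J|^2}{10\kappa},\qquad\mathcal I(Y)=\mathcal E(Y(0))+\mathcal J(Y),\tag{2.4}$$
where $\mathcal E(u,\theta)=\frac12\|u\|_{L^2}^2+\frac54\|\theta\|_{L^2}^2$. The infimum is over symmetric traceless $S$ and vector fields $J$ satisfying (1.2). For all other $Y$, set $\mathcal I(Y)=\infty$. Thus $\mathcal J$ is the Freidlin–Wentzell action of (1.2)–(1.3).

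If $f_1,f_2$ denote the left-hand sides of (1.2), then
$$\mathcal J(Y)=\int_0^T\frac1{4\nu}\|f_1\|_{\dot H^{-1}}^2+\frac5{8\kappa}\|f_2\|^2_{\dot H^{-1}}\,dt.$$
The infimum is attained at $S=-(\nabla+\nabla^{\mathsf T})\Delta^{-1}f_1$ and $J=-\frac52\nabla\Delta^{-1}f_2$. The reversed path is $\check Y(t)=(-u,\theta)(T-t)$.

### 2.2 Main result

**Theorem 2.1.** *Let $T>0$.*

*(i) Let $(G^\epsilon,q^\epsilon)$ be admissible paths with $\epsilon\to0$ and $\mathcal I_\epsilon$ bounded. Then a subsequence of $Y[G^\epsilon]$ converges in $\mathcal X$.*

*(ii) If moreover $Y[G^\epsilon]\to Y$ in $\mathcal X$, then*
$$\liminf\mathcal J_\epsilon\ge\mathcal J(Y),\qquad\liminf\mathcal I_\epsilon\ge\max\{\mathcal I(Y),\mathcal I(\check Y)\}.$$

*(iii) If $\mathcal I(Y)<\infty$ and $Y\in L^4(D)$, there are admissible paths such that $Y[G^\epsilon]\to Y$ in $\mathcal X$ and $\mathcal I_\epsilon\to\mathcal I(Y)$. Their densities are smooth and positive, and they satisfy (2.3) with equality. If $Y$ does not depend on $x_3$, neither do these paths.*

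Call a path *planar* if it does not depend on $x_3$. By Ladyzhenskaya's inequality, every planar path with $\mathcal I(Y)<\infty$ belongs to $L^4(D)$. The following corollary is therefore obtained by applying (i) and (ii) to almost minimizers, and (iii) to competitors.

**Corollary 2.2.** *On planar paths, the kinetic action $\Gamma$-converges to $\mathcal I$. For every bounded continuous $\Psi:\mathcal X\to\mathbb R$,*
$$\inf_{(G,q)}\{\mathcal I_\epsilon+\Psi(Y[G])\}\longrightarrow\min_Y\{\mathcal I(Y)+\Psi(Y)\},$$
*and limit points of almost minimizers are minimizers. The same convergence holds in three dimensions whenever the infimum on the right can be taken over $L^4$ paths.*

**Remark.** If $\mathcal J_\epsilon\to0$ in (ii), the limit solves the Navier–Stokes–Fourier system. Taking $q=GG_*$ recovers the convergence theorem of [GS09] for hard spheres on the torus.

**Remark.** We do not know (iii) for all three-dimensional paths, and there is a reason for this. Expanding the squares gives
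$$\mathcal I(\check Y)-\mathcal I(Y)=\mathcal E(Y(T))-\mathcal E(Y(0))+\int_0^T\nu\|\nabla u\|^2+\tfrac52\kappa\|\nabla\theta\|^2-(f_1,u)-\tfrac52(f_2,\theta)\,dt.$$
If (iii) held for both $Y$ and $\check Y$, then (ii) would force this quantity to vanish. So (iii) without a restriction would imply the energy equality for every Leray solution. The same obstruction was found for the fluid model in [GHW].

### 2.3 Gaussian fluctuations

**Assumption 1.** The pair $(u,\theta)$ is a smooth solution of (1.2) on $[0,T]$ with $S=J=0$. The functions $G^\epsilon=1+\epsilon g^\epsilon\ge0$ solve the Boltzmann equation. For some $\gamma\in(0,1]$,
$$|g^\epsilon-g|\le C\epsilon^\gamma(1+|v|)^{-3}M^{-1/2},\qquad g=u\cdot v+\theta e.$$

Bounds of this type come from the theory of strong solutions [Gu, GT]. We require no smallness of $(u,\theta)$.

Let $W_0$ and $W$ be independent white noises with intensities $dx\,Mdv$ and $dt\,dx\,d\mu$. The fluctuating Boltzmann equation is a linear equation with additive noise [Sp, BGSS23]. Its drift acts on test functions by
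$$\mathcal A^\epsilon\varphi=\epsilon^{-1}v\cdot\nabla_x\varphi+\epsilon^{-2}[G^\epsilon_*\overline\nabla\varphi].$$
Its solution, with Poisson initial fluctuations, is given by duality:
$$\zeta^\epsilon_t(\varphi)=\int\sqrt{G^\epsilon(0)}\,\varphi^\epsilon(0)\,dW_0+\frac1{\sqrt2\,\epsilon}\int_{s\le t}\sqrt{G^\epsilon G^\epsilon_*}\;\overline\nabla\varphi^\epsilon(s)\,dW,\tag{2.5}$$
where $(\partial_s+\mathcal A^\epsilon)\varphi^\epsilon=0$ and $\varphi^\epsilon(t)=\varphi$.

Take $\varphi=\Phi_t\cdot v+\Theta_te$, with $\Phi_t,\Theta_t$ smooth and $\operatorname{div}\Phi_t=0$. From these terminal data, solve the adjoint linearized system
$$\begin{aligned}\partial_s\Phi+(\nabla\Phi+\nabla\Phi^{\mathsf T})u+\tfrac52\theta\nabla\Theta+\nu\Delta\Phi+\nabla\varpi&=0,\qquad\operatorname{div}\Phi=0,\\ \partial_s\Theta+u\cdot\nabla\Theta+\kappa\Delta\Theta&=0.\end{aligned}\tag{2.6}$$
Define
$$\zeta_t(\varphi)=\int(\Phi(0)\cdot v+\Theta(0)e)\,dW_0+\frac1{\sqrt2}\int_{s\le t}\overline\nabla\big(\hat A:\nabla\Phi+\hat B\cdot\nabla\Theta\big)\,dW.\tag{2.7}$$
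Integrating $2^{-1/2}\overline\nabla\hat A$ and $2^{-1/2}\overline\nabla\hat B$ against $W$ in the collision variables gives white noises $S$ and $J$. By (2.1)–(2.2), they are independent and have the covariances (1.3). Hence $\zeta_t(\varphi)=(\mathsf u_t,\Phi_t)+\frac52(\vartheta_t,\Theta_t)$, where $(\mathsf u,\vartheta)$ solves the linearization of (1.2) about $(u,\theta)$, driven by these noises.

**Theorem 2.3.** *Under Assumption 1, for $t\le T$ and small $\epsilon$,*
$$\mathbb E|\zeta^\epsilon_t(\varphi)-\zeta_t(\varphi)|^2\le C_\varphi\,\epsilon^\gamma.$$

**Remark.** The energy identity for (2.6) gives
$$\mathbb E\,\zeta_t(\varphi)^2=\|\Phi_t\|^2+\tfrac52\|\Theta_t\|^2-\int_0^t\!\!\int\big(2\,\Phi\otimes\Phi:\nabla u+5\,\Theta\,\Phi\cdot\nabla\theta\big).$$
The first two terms are the equilibrium white noise. The last term describes the correlations created by gradients, predicted in [KCD].

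### 2.4 Strategy of the proof

A bound on the action controls the distance from $\sqrt q$ to both $\sqrt{GG_*}$ and $\sqrt{G'G'_*}$. This replaces the entropy production bound of the deterministic theory. We then follow the scheme of [GS04, GS09]: square roots, relaxation, dispersion and removal of conservation defects. Acoustic waves are handled as in [LM]. Since $q$ is arbitrary, we prove all these steps here. One further weak limit survives, that of $\epsilon^{-2}(\sqrt q-\sqrt{GG_*})$. Its components along $\overline\nabla\hat A$ and $\overline\nabla\hat B$ are $S$ and $J$, and Bessel's inequality gives the sharp constants.

For (iii), we build a density that satisfies the local conservation laws exactly, and then solve for the collision rate. Theorem 2.3 rests on a perturbed test function and on energy estimates with two weights.

## 3 Preliminary results

### 3.1 Elementary identities

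If $k$ is symmetric in $(v,v_*)$ and $k'=-k$, then
$$\langle\!\langle fk\rangle\!\rangle=-\tfrac14\langle\!\langle k\,\overline\nabla f\rangle\!\rangle.\tag{3.1}$$
If $f,g\in\ker L$, the product $(f+f_*)(g+g_*)$ is invariant under collisions, so
$$\overline\nabla(fg)=(fg_*+f_*g)-(fg_*+f_*g)'.\tag{3.2}$$
Write an element of $\ker L$ as $g=u\cdot v+\theta e+p|v|^2/5$. Then $u=\langle vg\rangle$, $\theta=\frac25\langle eg\rangle$ and $p=\frac13\langle|v|^2g\rangle$. Gaussian integration gives
$$\langle g^2\rangle=|u|^2+\tfrac52\theta^2+\tfrac35p^2,\qquad\tfrac12\langle Ag^2\rangle=u\otimes u-\tfrac13|u|^2I,\qquad\tfrac12\langle Bg^2\rangle=u\left(\tfrac52\theta+p\right).\tag{3.3}$$
By (2.1), (2.2) and Bessel's inequality, every $k\in L^2(\mu)$ satisfies
$$\|k\|_\mu^2\ge\frac1{8\nu}\big|\langle\!\langle k\overline\nabla\hat A\rangle\!\rangle\big|^2+\frac1{10\kappa}\big|\langle\!\langle k\overline\nabla\hat B\rangle\!\rangle\big|^2.\tag{3.4}$$

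**Lemma 3.1.** *On a finite measure space, let $a_n,b_n\ge0$ tend to $1$ in measure. Suppose that $\delta_n^{-1}(\sqrt{a_n}-\sqrt{b_n})\rightharpoonup f$ in $L^2$. Then $\liminf\delta_n^{-2}\int b_nh(a_n/b_n)\ge2\|f\|^2$.*

*Proof.* On the set $\{|a_n/b_n-1|\le\eta\}$, we have $b_nh(a_n/b_n)\ge(2-C\eta)(\sqrt{a_n}-\sqrt{b_n})^2$. The indicator of this set tends to $1$ in measure, so multiplying by it does not change the weak limit. Use weak lower semicontinuity and let $\eta\to0$. ∎

### 3.2 Consequences of a bound on the action

From here to the end of Section 5, we consider a sequence of admissible paths with $\epsilon\to0$ and $\mathcal I_\epsilon\le C$. We omit the index $\epsilon$. Set
$$\phi=\frac2\epsilon(\sqrt G-1),\qquad\mathsf h=\frac{\langle h(G)\rangle}{\epsilon^2},\qquad r=\frac{\sqrt q-\sqrt{GG_*}}{\epsilon^2},\qquad\mathsf d=\frac{\sqrt{G'G'_*}-\sqrt{GG_*}}{\epsilon^2},$$
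and $R=|r|+|r'|+|\mathsf d|$.

Since $h(z)\ge(\sqrt z-1)^2$, we have $|\phi|_2^2\le4\mathsf h$. By (2.3), $\int\mathsf h\,dx$ is bounded uniformly in $t$, and both $r$ and $r-\mathsf d$ are bounded in $L^2(dt\,dx\,d\mu)$. Hence $\|R\|_\mu$ is bounded in $L^2(D)$.

Direct expansion gives
$$\epsilon^{-1}\overline\nabla\phi=2\mathsf d-\tfrac12(\phi'\phi'_*-\phi\phi_*).\tag{3.5}$$
It also shows that $j=\epsilon^{-2}(q'-q)$ satisfies
$$\big|j-2(\mathsf d+r'-r)\sqrt{GG_*}\big|\le\epsilon^2R^2.\tag{3.6}$$

Fix a $C^1$ function $\beta$ with $0\le\beta'\le1$, such that $\beta(z)=z-1$ for $z\le2$ and $\beta$ is constant for $z\ge3$. Let $\psi=\beta(G)/\epsilon$. Then $|\psi|$ is comparable to $\min(|\phi|,1/\epsilon)$, and
$$|\psi-\phi|\le C|\phi|\min(1,\epsilon|\phi|).\tag{3.7}$$
Definition 1(b) and (3.6) give
$$(\epsilon\partial_t+v\cdot\nabla_x)\psi=\Sigma:=\beta'(G)[j],\qquad|\beta'(G)j|\le CR\big(1+\epsilon|\phi_*|\mathbf 1_{G_*>2}\big)+\epsilon^2R^2.\tag{3.8}$$

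**Lemma 3.2.** *There is $c_0>0$ such that, almost everywhere in $D$:*

*(a) $|\phi^\perp|_\sharp\le C\epsilon(\|\mathsf d\|_\mu+|\phi|_2^2)$ wherever $\epsilon|\phi|_2\le c_0$;*

*(b) $|\phi|_\sharp^2\le C(|\phi|_2\,\mathsf h^{1/2}+\epsilon^2\|\mathsf d\|_\mu^2)$;*

*(c) $|\psi|_4^2\le C(\|\mathsf d\|_\mu+|\phi|_2^2)$.*

*In particular, $|\phi|_\sharp$ and $|\psi|_4$ are bounded in $L^2(D)$.*

*Proof.* Young's inequality gives
$$\tfrac14|v|^2G\le h(G)+e^{|v|^2/4}.\tag{3.9}$$
Thus $|\phi|_\sharp$ is finite almost everywhere. Since $b\le|v|+|v_*|$, we have $\|\phi\phi_*\|_\mu\le C|\phi|_2|\phi|_\sharp$. By (2.1) and (3.5),
$$|\phi^\perp|_\sharp\le C\epsilon\big(\|\mathsf d\|_\mu+|\phi|_2|\phi^\perp|_\sharp+|\phi|_2^2\big).$$
Where $\epsilon|\phi|_2\le c_0$, the middle term can be absorbed. This proves (a), and (b) follows on the same set.

Elsewhere, $\epsilon^{-2}\le C\mathsf h$. Then (3.9) gives $\langle(1+|v|)^2\phi^2\rangle\le C(\epsilon^{-2}+\mathsf h)\le C\mathsf h$, and Cauchy–Schwarz proves (b). On that set we also have $|\phi^\perp|_2\le|\phi|_2\le C\epsilon|\phi|_2^2$. Consequently
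$$|\phi^\perp|_2\le C\epsilon(\|\mathsf d\|_\mu+|\phi|_2^2)\quad\text{almost everywhere in }D.$$
By distinguishing whether $|\phi^\perp|\le|\Pi\phi|$, we get $\psi^2\le C(\Pi\phi)^2+C|\phi^\perp|/\epsilon$. Taking the $L^2(Mdv)$ norm proves (c). ∎

## 4 Compactness of paths with bounded action

By (3.8), Cauchy–Schwarz and the bound $|\psi|\le C\min(|\phi|,1/\epsilon)$,
$$\langle|\Sigma|\rangle+\langle|\psi\Sigma|\rangle\le C\|R\|_\mu(1+|\phi|_\sharp)+C\epsilon\|R\|_\mu^2.$$
The right-hand side is bounded in $L^1(D)$. Apply Definition 1(b) to $\beta$ and to $\beta^2$, and integrate along characteristics. For $k=1,2$ and $0<\sigma\le1$, we obtain
$$\int_{\epsilon\sigma}^T\!\int\big\langle|\psi^k(t,x,v)-\psi^k(t-\epsilon\sigma,x-\sigma v,v)|\big\rangle\,dx\,dt\le C\sigma.\tag{4.1}$$

**Proposition 4.1.** *The sequence $|\phi|_\sharp^2$ is uniformly integrable on $D$, and $|\phi^\perp|_\sharp\to0$ in $L^2(D)$.*

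*Proof.* Let $E=\{(t,x)\in D:|\phi|_2>\lambda\}$. Each time section of $E$ has measure at most $C\lambda^{-2}$. The density of $x+\sigma v$ on the torus, under $Mdv$, is at most $C\sigma^{-3}$. Hence
$$\langle\mathbf 1_E(t+\epsilon\sigma,x+\sigma v)\rangle\le C\sigma^{-3}\lambda^{-2}.$$
Use (4.1) with $k=2$, then Cauchy–Schwarz in $v$ and Lemma 3.2(c):
$$\int_E\langle\psi^2\rangle\le C(\sigma+\epsilon)+\int_D\langle\mathbf 1_E(t+\epsilon\sigma,x+\sigma v)\psi^2\rangle\le C(\sigma+\epsilon)+C\sigma^{-3/2}\lambda^{-1}.$$
The term $C\epsilon$ accounts for the times $t<\epsilon\sigma$.

For large $\Lambda$, splitting according to whether $G\le\Lambda$ gives
$$\phi^2\le C\Lambda\psi^2+\frac{C\,h(G)}{\epsilon^2\log\Lambda}.$$
Choose $\Lambda$ large, then $\sigma$ small, then $\lambda$ large. This shows that $\lim_{\lambda\to\infty}\limsup_\epsilon\int_E|\phi|_2^2=0$. By Lemma 3.2(b), the same holds for $|\phi|_\sharp^2$.

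Outside $E$, and for small $\epsilon$, Lemma 3.2(a) gives $|\phi^\perp|_\sharp\le C\epsilon(\|\mathsf d\|_\mu+\lambda^2)$. Both assertions follow. ∎

**Corollary 4.2.** *The following quantities tend to $0$ in $L^2(D)$:*
$$|\phi\mathbf 1_{G>2}|_\sharp,\qquad|\psi-\Pi\phi|_3,\qquad|\phi\mathbf 1_{G\le2}-\Pi\phi|_3,\qquad|\epsilon^{-1}\mathbf 1_{G>2}|_3.$$

*Proof.* We have $|\Pi\phi|\le C|\phi|_2(1+|v|^2)$. By Proposition 4.1, $(1+|v|)\phi^2$ is therefore uniformly integrable for $dt\,dx\,Mdv$. Since $\epsilon\phi\to0$ in measure, the first claim follows.

Together with (3.7), this also proves the other three claims with $|\cdot|_2$ in place of $|\cdot|_3$. The three functions concerned are dominated by $C|\psi|+|\Pi\phi|$, which is bounded in $L^2(D;L^4(Mdv))$. Interpolation concludes the proof. ∎

Write $\Pi\phi=\sum_{k=1}^5U_k(t,x)e_k(v)$ in a basis of $\ker L$. Let $P_N$ be the projection onto spatial frequencies at most $N$.

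**Proposition 4.3.** $\lim_{N\to\infty}\limsup_\epsilon\|U-P_NU\|_{L^2(D)}=0$.

*Proof.* Choose $w_i\in C_c^\infty(\mathbb R^3)$ with $\int w_ie_k\,dv=\delta_{ik}$. By Corollary 4.2 and (4.1) with $k=1$,
$$U_i(t,x)=\sum_k\int w_i(v)e_k(v)\,U_k(t-\epsilon\sigma,x-\sigma v)\,dv+O(\sigma)+o(1)$$
in $L^1((\epsilon\sigma,T)\times\mathbb T^3)$. The spatial gradient of the sum is $O(1/\sigma)$ in $L^1$. For a spatial mollifier $\eta_\delta$, it follows that
$$\limsup_\epsilon\|U-\eta_\delta*U\|_{L^1(D)}\le C(\sigma+\delta/\sigma).$$
Take $\sigma=\sqrt\delta$. The functions $|U|^2$ are uniformly integrable, and by Jensen's inequality so are the functions $|\eta_\delta*U|^2$, uniformly in $\delta$. The difference is therefore also small in $L^2(D)$. For fixed $\delta$, the sequence $\eta_\delta*U$ is bounded in $L^2(0,T;H^1)$, which proves the claim. ∎

## 5 Identification of the limit points

### 5.1 Approximate conservation laws

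Let $K=100|\log\epsilon|$, and write $\xi_K=\xi\mathbf 1_{|v|^2\le K}$.

**Lemma 5.1.** *For $\xi\in\ker L$, we have $\epsilon^{-1}\langle\xi_K\Sigma\rangle\to0$ in $L^1(D)$.*

*Proof.* The set
$$\Gamma=\{|v|^2+|v_*|^2\le K,\ \max(G,G_*,G',G'_*)\le2\}$$
is invariant under exchange and under collisions. On it, $\xi_K\beta'(G)=\xi$. By (3.1), it contributes nothing to $\langle\xi_K\Sigma\rangle=\langle\!\langle\xi_K\beta'(G)j\rangle\!\rangle$. On its complement, (3.8) gives
$$\epsilon^{-1}|\langle\xi_K\Sigma\rangle|\le C\|R\|_\mu\Big(\epsilon^{-1}\|\xi\mathbf 1_{\Gamma^c}\|_\mu+|\phi\mathbf 1_{G>2}|_\sharp\Big)+C\epsilon K\|R\|_\mu^2.$$
Bound $|\xi|$ by the invariant weight $C(1+|v|^2+|v_*|^2)$. Symmetry and Hölder's inequality then give
$$\epsilon^{-2}\|\xi\mathbf 1_{\Gamma^c}\|_\mu^2\le C\epsilon^{-2}\langle(1+|v|)^5\mathbf 1_{G>2}\rangle+C\epsilon\le C|\epsilon^{-1}\mathbf 1_{G>2}|_3^2+C\epsilon.$$
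Corollary 4.2 concludes the proof. ∎

**Lemma 5.2.** *For $Z=A$ or $Z=B$,*
$$\epsilon^{-1}\langle Z\psi\rangle=\tfrac12\langle Z(\Pi\phi)^2\rangle+\tfrac12\langle\!\langle\mathsf d\,\overline\nabla\hat Z\rangle\!\rangle+o(1)\quad\text{in }L^1(D).$$

*Proof.* The function $\epsilon^{-1}(\psi-\phi)$ equals $\phi^2/4$ where $G\le2$. Elsewhere it is bounded by $C\epsilon^{-1}|\phi|$. By Corollary 4.2 and Hölder's inequality,
$$\epsilon^{-1}\langle Z(\psi-\phi)\rangle=\tfrac14\langle Z(\Pi\phi)^2\rangle+o(1).$$
Next, (2.1) and (3.5) give
$$\epsilon^{-1}\langle Z\phi\rangle=\tfrac12\langle\!\langle\mathsf d\,\overline\nabla\hat Z\rangle\!\rangle-\tfrac18\langle\!\langle(\phi'\phi'_*-\phi\phi_*)\overline\nabla\hat Z\rangle\!\rangle.$$
The last term is a quadratic form in $\phi$, continuous for $|\cdot|_\sharp$. By Proposition 4.1, we may replace $\phi$ by $\Pi\phi$ in it. It then equals $\frac14\langle Z(\Pi\phi)^2\rangle$, by (3.2) and (2.1). ∎

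Define
$$\tilde u=\langle v_K\psi\rangle,\qquad\tilde\theta=\tfrac25\langle e_K\psi\rangle,\qquad\tilde p=\tfrac13\langle(|v|^2)_K\psi\rangle.$$
These fields are bounded in $L^2_x$, uniformly in time. They differ from the coefficients of $\Pi\phi$ by $o(1)$ in $L^2(D)$. Since $|\psi|\le2/\epsilon$, removing the cutoff $K$ from a polynomial moment of $\psi$ changes it by $O(\epsilon^{10})$, uniformly. Lemma 5.1 therefore gives
$$\begin{aligned}\partial_t\tilde u+\epsilon^{-1}\nabla\tilde p+\operatorname{div}\big(\epsilon^{-1}\langle A\psi\rangle\big)&=o(1),\\ \tfrac52\partial_t\tilde\theta+\operatorname{div}\big(\epsilon^{-1}\langle B\psi\rangle\big)&=o(1),\\ \partial_t\tilde p+\tfrac53\epsilon^{-1}\operatorname{div}\tilde u+\tfrac23\operatorname{div}\big(\epsilon^{-1}\langle B\psi\rangle\big)&=o(1).\end{aligned}\tag{5.1}$$
Each spatial Fourier coefficient of the errors tends to $0$ in $L^1(0,T)$.

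### 5.2 Proof of Theorem 2.1(i)

By (5.1) and Lemma 5.2, each Fourier coefficient of $(\mathbb P\tilde u,\tilde\theta)$ has a time derivative that is the sum of a bounded sequence in $L^2(0,T)$ and a sequence tending to $0$ in $L^1(0,T)$. By Ascoli's theorem, a subsequence of $(\mathbb P\tilde u,\tilde\theta)$ converges in $C([0,T];H^{-2})$ to some $Y=(u,\theta)$. The limit is weakly continuous in $L^2$. By Proposition 4.3, the convergence also holds in $L^2(D)$.

It remains to compare these fields with the true moments. We have
$$0\le\epsilon^{-1}(G-1)-\psi\le\epsilon^{-1}G\mathbf 1_{G>2}.$$
Use $G\mathbf 1_{G>2}\le Ch(G)$ where $|v|^2\le K$, and (3.9) elsewhere. This gives
$$\sup_t\int\big\langle(1+|v|^2)\,|\epsilon^{-1}(G-1)-\psi|\big\rangle\,dx\le C\epsilon K\to0.$$
Since $L^1(\mathbb T^3)\subset H^{-2}$, we conclude that $Y[G]\to Y$ in $\mathcal X$. ∎

### 5.3 Proof of Theorem 2.1(ii)

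We may first pass to a subsequence realizing the lower limit in question. After further extraction,
$$\phi\rightharpoonup g=u\cdot v+\theta e+p|v|^2/5,\qquad r\rightharpoonup r_0,\qquad\mathsf d\rightharpoonup\mathsf d_0$$
weakly in the respective $L^2$ spaces. For the moment, $u$ denotes the weak limit of $\tilde u$.

**Step 1: the dissipative fluxes.** We have $\beta'(G)\sqrt{GG_*}\to1$ in $L^2(dt\,dx\,d\mu)$. By (3.6), the limit of (3.8) is
$$v\cdot\nabla_xg=2[\mathsf d_0+r_0'-r_0].\tag{5.2}$$
By (3.1), the right-hand side is orthogonal to $\ker L$. Hence $\operatorname{div}u=0$ and $\nabla p=0$. In particular, $u$ is the field found in Section 5.2, and $v\cdot\nabla_xg=A:\nabla u+B\cdot\nabla\theta$.

Define
$$S=\langle\!\langle r_0\overline\nabla\hat A\rangle\!\rangle,\qquad J=\langle\!\langle r_0\overline\nabla\hat B\rangle\!\rangle.$$
Testing (5.2) against $\hat A$ and $\hat B$, and using (3.1) and (2.2), we find
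$$\tfrac12\langle\!\langle\mathsf d_0\overline\nabla\hat A\rangle\!\rangle=S-\nu(\nabla u+\nabla u^{\mathsf T}),\qquad\tfrac12\langle\!\langle\mathsf d_0\overline\nabla\hat B\rangle\!\rangle=J-\tfrac52\kappa\nabla\theta.\tag{5.3}$$
Thus $u,\theta\in L^2(0,T;H^1)$, by Korn's inequality.

**Step 2: the convection terms.** Let $w=\tilde u-\mathbb P\tilde u$. It is a gradient and tends weakly to $0$. Since $\mathbb P\tilde u$ and $\tilde\theta$ converge strongly, all products in (3.3) pass to the limit except $w\otimes w$ and $w\tilde p$.

By Proposition 4.3, it suffices to treat these two products after applying $P_N$ to each factor, with $N$ fixed. The truncated fields are bounded in $L^\infty_tC^1_x$. By (5.1), they satisfy
$$\epsilon\partial_tw+\nabla\tilde p=o(1),\qquad\epsilon\partial_t\tilde p+\tfrac53\operatorname{div}w=o(1)$$
in $L^1_tC_x$. Therefore
$$\begin{aligned}\operatorname{div}(w\otimes w)&=\nabla\left(\tfrac12|w|^2-\tfrac3{10}\tilde p^2\right)-\tfrac35\epsilon\partial_t(w\tilde p)+o(1),\\ \operatorname{div}(w\tilde p)&=-\epsilon\partial_t\left(\tfrac12|w|^2+\tfrac3{10}\tilde p^2\right)+o(1).\end{aligned}$$
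So $\mathbb P\operatorname{div}(w\otimes w)$ and $\operatorname{div}(w\tilde p)$ tend to $0$ as distributions. Also $\operatorname{div}(up)=0$. Passing to the limit in (5.1), with Lemma 5.2 and (5.3), shows that $(Y,S,J)$ satisfies (1.2).

**Step 3: the action.** Both $q$ and $GG_*$ tend to $1$ in measure. Lemma 3.1 and (3.4) give
$$\liminf\mathcal J_\epsilon\ge\int_D\|r_0\|_\mu^2\ge\int_D\frac{|S|^2}{8\nu}+\frac{|J|^2}{10\kappa}\ge\mathcal J(Y).$$
At a fixed time $t$, the sequences $\phi(t)$ and $\psi(t)$ have the same weak limit points, by (3.7). Lemma 3.1 and (3.3) then give
$$\liminf\epsilon^{-2}H(G(t))\ge\mathcal E(Y(t)).$$
Taking $t=0$ proves that $\liminf\mathcal I_\epsilon\ge\mathcal I(Y)$.

Finally, $\epsilon^{-2}(\sqrt q-\sqrt{G'G'_*})\rightharpoonup r_0-\mathsf d_0$. By (5.3), the components of this limit along $\overline\nabla\hat A$ and $\overline\nabla\hat B$ are
$$2\nu(\nabla u+\nabla u^{\mathsf T})-S\qquad\text{and}\qquad5\kappa\nabla\theta-J.$$
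Up to sign and time reversal, these fields solve (1.2) for $\check Y$. Apply the same two bounds to the left-hand side of (2.3) at $t=T$. This gives $\liminf\mathcal I_\epsilon\ge\mathcal I(\check Y)$. ∎

## 6 Construction of optimal paths

We prove Theorem 2.1(iii). By (ii) and a diagonal argument, it suffices to find, for each $\eta>0$, paths converging to $Y$ with $\limsup\mathcal I_\epsilon\le\mathcal I(Y)+\eta$. All operations below preserve independence of $x_3$.

### 6.1 Reduction to smooth paths

If $Y\in L^4(D)$ has finite action, then $\partial_tY\in L^2(0,T;H^{-1})$ and the spatial mean of $Y$ is constant in time. Reflect $Y$ at the endpoints of $[0,T]$ and mollify it in $(t,x)$. The approximations converge in $L^4(D)\cap L^2H^1$, and their time derivatives converge in $L^2H^{-1}$. They therefore converge in $C([0,T];L^2)$, and their actions converge. So we may assume that $Y=(u,\theta)$ is smooth.

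Let $S,J$ be the smooth minimizers in (2.4), and put
$$S_0=S-\nu(\nabla u+\nabla u^{\mathsf T}),\qquad J_0=J-\tfrac52\kappa\nabla\theta.$$
For a smooth pressure $p$ with zero mean,
$$\partial_tu+\operatorname{div}(u\otimes u+S_0)+\nabla p=0,\qquad\tfrac52\big(\partial_t\theta+\operatorname{div}(u\theta)\big)+\operatorname{div}J_0=0.\tag{6.1}$$

### 6.2 Exact conservation laws

Consider a gas with density $n$, bulk velocity $\epsilon U$, pressure $P$, traceless stress $\epsilon^2S_\epsilon$ and heat flux $\epsilon^2J_\epsilon$. Its energy is $E=\frac32P+\frac12\epsilon^2n|U|^2$. The conservation laws of (1.1) read
$$\begin{aligned}\partial_tn+\operatorname{div}(nU)&=0,\\ \partial_t(nU)+\operatorname{div}(nU\otimes U+S_\epsilon)+\epsilon^{-2}\nabla P&=0,\\ \partial_tE+\operatorname{div}\big((E+P)U+\epsilon^2S_\epsilon U+\epsilon J_\epsilon\big)&=0.\end{aligned}\tag{6.2}$$
Choose
$$n=1-\epsilon\theta,\qquad nU=u+\epsilon\nabla\Delta^{-1}\partial_t\theta,\qquad P=1+\epsilon^2\Big(p-\tfrac13\int n|U|^2dx\Big).$$
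The first equation then holds, and the total momentum and energy are constant.

With $S_0$ in place of $S_\epsilon$, the second equation has an error of zero mean. By (6.1), this error is $O(\epsilon)$ in every $C^k$ norm. Any smooth vector field $f$ of zero mean is the divergence of the symmetric traceless tensor
$$\tfrac14(\nabla+\nabla^{\mathsf T})\mathbb Pz+\tfrac34(\nabla+\nabla^{\mathsf T})z-\tfrac12(\operatorname{div}z)I,\qquad z=\Delta^{-1}f,$$
as in [DS]. Hence the second equation holds for some $S_\epsilon=S_0+O(\epsilon)$.

Next, $\operatorname{div}U=\epsilon(\partial_t\theta+\operatorname{div}(u\theta))+O(\epsilon^2)$. With $J_0$ in place of $J_\epsilon$, the third equation therefore has an error of zero mean and of size $O(\epsilon^2)$. Applying $\nabla\Delta^{-1}$ to this error gives $J_\epsilon=J_0+O(\epsilon)$ such that (6.2) holds exactly.

### 6.3 The density and the collision rate

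Fix $\delta>0$. Choose $\hat A^\delta,\hat B^\delta\in C_c^\infty$ within $\delta$ of $\hat A,\hat B$ for $|\cdot|_\sharp$, with the same moments against $1,v,|v|^2,A,B$. This is possible because $C_c^\infty$ is dense and there are finitely many constraints. Put
$$\tau=P/n,\qquad V=\frac{v-\epsilon U}{\sqrt\tau},\qquad\mathcal M=n\tau^{-3/2}M(V),$$
and define
$$F=MG=\mathcal M\big(1+\epsilon^2k_\epsilon(V)\big),\qquad k_\epsilon=\frac{\hat A^\delta:S_\epsilon}{2\nu P}+\frac{2\hat B^\delta\cdot J_\epsilon}{5\kappa P\sqrt\tau}.$$
For small $\epsilon$, the density $F$ is smooth and positive. By (2.2), its moments are those in (6.2). Since $\tau=1+\epsilon\theta+O(\epsilon^2)$, we have $Y[G]\to Y$ and $\epsilon^{-2}H(G(0))\to\mathcal E(Y(0))$.

Let $Q(F,F)=M[G'G'_*-GG_*]$ be the collision integral, and define $\mathcal R_\epsilon$ by
$$\epsilon^2\partial_tF+\epsilon v\cdot\nabla_xF-Q(F,F)=\epsilon^2\mathcal M\,\mathcal R_\epsilon(t,x,V).$$
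From now on, $L$, $\Pi$ and $\overline\nabla$ act in the variable $V$. By (6.2), $\Pi\mathcal R_\epsilon=0$. Since $k_\epsilon$ is bounded,
$$Q(F,F)=n\sqrt\tau\,\mathcal M\big(-\epsilon^2Lk_\epsilon+O(\epsilon^4(1+|V|))\big).$$
Differentiating $F$, we get
$$\mathcal R_\epsilon=A:\nabla u+B\cdot\nabla\theta+Lk_0+O\big(\epsilon(1+|V|)^3\big),$$
where $k_0$ is the limit of $k_\epsilon$. By (2.1), the solution $\pi_\epsilon\perp\ker L$ of $n\sqrt\tau L\pi_\epsilon=\mathcal R_\epsilon$ converges for $|\cdot|_\sharp$, uniformly on $D$, to
$$\pi_0=\hat A:\nabla u+\hat B\cdot\nabla\theta+k_0=\frac{\hat A:S}{2\nu}+\frac{2\hat B\cdot J}{5\kappa}+O(\delta).\tag{6.3}$$

Only the part of $q$ that is odd under collisions enters (1.1). We use this freedom to keep $q$ positive. Set
$$w=\begin{cases}\frac12\overline\nabla\pi_\epsilon&\text{if }|\overline\nabla\pi_\epsilon|\le1/\epsilon,\\(\overline\nabla\pi_\epsilon)_+&\text{otherwise},\end{cases}\qquad MM_*\,q=FF_*+\epsilon^2\mathcal M\mathcal M_*\,w.$$
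In both cases $w'-w=-\overline\nabla\pi_\epsilon$. Hence $M[q'-q]=Q(F,F)+\epsilon^2\mathcal M\mathcal R_\epsilon$, and (1.1) holds exactly. Moreover, $q/(GG_*)\ge1-\epsilon$ for small $\epsilon$.

The density $F$ and its derivatives have Gaussian decay, and $|\log G|\le C(1+|v|^2)$. By Cauchy–Schwarz, the measure $q\,d\mu$ has moments of all orders. The entropy computation following Definition 1 is therefore valid, and the path is admissible with equality in (2.3).

Finally, $h(1+z)\le\frac12(1+C\epsilon)z^2$ for $z\ge-\epsilon$. Also $w\to\frac12\overline\nabla\pi_0$ in $L^2(dt\,dx\,d\mu)$. Using (2.1), (2.2) and (6.3), we obtain
$$\limsup\mathcal J_\epsilon\le\frac1{16}\int_D\|\overline\nabla\pi_0\|_\mu^2=\frac14\int_D\langle\pi_0L\pi_0\rangle=\int_D\Big(\frac{|S|^2}{8\nu}+\frac{|J|^2}{10\kappa}\Big)+O(\delta).$$
Since $\delta$ is arbitrary, this proves Theorem 2.1(iii). ∎

## 7 Gaussian fluctuations and perturbed test functions

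### 7.1 Weighted estimates

For $0<a\le1$, let $(\cdot,\cdot)_a$ be the scalar product of $L^2(M^adv)$, and set $|f|_{a,\sharp}^2=\int(1+|v|)f^2M^adv$. Write $\mathcal N_k\varphi=[k_*\overline\nabla\varphi]$, so that
$$\mathcal A^\epsilon=\epsilon^{-1}v\cdot\nabla_x-\epsilon^{-2}L+\epsilon^{-1}\mathcal N_{g^\epsilon}.$$

**Lemma 7.1.** *Let $0<a\le1$.*

*(a) We have $(f,Lf)_a\ge c|f|_{a,\sharp}^2-C|f|_2^2$. The norms $|\hat A|_{a,\sharp}$ and $|\hat B|_{a,\sharp}$ are finite.*

*(b) If $|k|\le(1+|v|)^{-3}M^{-1/2}$, then $|(f,\mathcal N_k\varphi)_a|\le C|f|_{a,\sharp}|\varphi^\perp|_{a,\sharp}$.*

*Proof.* Write $L=[1]-\mathcal K$, where the collision frequency $[1]$ is comparable to $1+|v|$. Grad's estimate [CIP] bounds the kernel of $M^{1/2}\mathcal KM^{-1/2}$ at $(v,w)$ by
$$C(z+z^{-1})\exp\Big(-\frac{z^2}8-\frac{m^2}{8z^2}\Big),\qquad z=|v-w|,\quad m=\big||v|^2-|w|^2\big|.$$
Changing the weight from $M$ to $M^a$ multiplies this kernel by at most $e^{(1-a)m/4}$. The product is at most $C(z+z^{-1})e^{-az^2/8}$, which is an integrable convolution kernel. Hence $\mathcal K$ is bounded on $L^2(M^a)$. Since $[1]$ dominates this bound outside a ball, the inequality in (a) follows.

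The same argument applies to the weights $\min(M^a,\ell M)$, uniformly in $\ell\ge1$. Apply it to $L\hat A=A$ and $L\hat B=B$, and let $\ell\to\infty$. This completes the proof of (a).

For (b), note that
$$M^a|k_*|M_*\le C\,\big(M^{a/2}(1+|v_*|)^{-3}\big)\,(MM_*)^{a/2}.$$
Apply Cauchy–Schwarz, and use the invariance of $(MM_*)^ab\,dv\,dv_*d\omega$ together with $\overline\nabla\varphi=\overline\nabla\varphi^\perp$. ∎

Fix $a=\gamma/2$. By the lemma, $\epsilon^{-1}\mathcal N_{g^\epsilon}$ is small relative to the damping $\epsilon^{-2}[1]$. A fixed-point argument therefore solves the backward equation for $\varphi^\epsilon$, for small $\epsilon$, with the usual energy identities in $L^2(M)$ and $L^2(M^a)$.

### 7.2 Construction of the corrector

Let $(\Phi,\Theta,\varpi)$ solve (2.6), and define
$$\varphi_0=\Phi\cdot v+\Theta e,\qquad\varphi_1=\hat A:\nabla\Phi+\hat B\cdot\nabla\Theta+\varpi\frac{|v|^2}5-(u\Theta+\kappa\nabla\Theta)\cdot v.$$
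Since $v\cdot\nabla_x\varphi_0=L\varphi_1$, we have $(\partial_s+\mathcal A^\epsilon)(\varphi_0+\epsilon\varphi_1)=\mathcal R_0+\mathcal R_1$, where
$$\mathcal R_0=\partial_s\varphi_0+v\cdot\nabla_x\varphi_1+\mathcal N_g\varphi_1,\qquad\mathcal R_1=\epsilon\partial_s\varphi_1+\mathcal N_{g^\epsilon-g}\varphi_1.$$
In the dual norms of $|\cdot|_\sharp$ and $|\cdot|_{a,\sharp}$, we have $\mathcal R_0=O(1)$ and $\mathcal R_1=O(\epsilon^\gamma)$.

We claim that $\mathcal R_0$ is orthogonal to $\ker L$. Let $k=\mathsf u\cdot v+\vartheta e+\mathsf p|v|^2/5$. By symmetry and (3.2), $\langle k\,\mathcal N_g\varphi_1\rangle=\langle kg\,L\varphi_1\rangle$. Polarizing (3.3) and using (2.2), we find
$$\begin{aligned}\langle k\,\partial_s\varphi_0\rangle&=\mathsf u\cdot\partial_s\Phi+\tfrac52\vartheta\,\partial_s\Theta,\\ \langle k\,v\cdot\nabla_x\varphi_1\rangle&=\mathsf u\cdot(\nu\Delta\Phi+\nabla\varpi)+\tfrac52\kappa\vartheta\,\Delta\Theta-\mathsf p\,u\cdot\nabla\Theta,\\ \langle k\,\mathcal N_g\varphi_1\rangle&=\mathsf u\cdot\big((\nabla\Phi+\nabla\Phi^{\mathsf T})u+\tfrac52\theta\nabla\Theta\big)+\left(\tfrac52\vartheta+\mathsf p\right)u\cdot\nabla\Theta.\end{aligned}$$
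The sum vanishes by (2.6), which proves the claim.

### 7.3 Proof of Theorem 2.3

Let $y=\varphi^\epsilon-\varphi_0-\epsilon\varphi_1$, so that $y(t)=-\epsilon\varphi_1(t)$. Double bars now denote the preceding norms, integrated in $L^2(\mathbb T^3)$, and $\|y\|$ is the norm of $L^2(Mdv\,dx)$. By (2.1) and Lemma 7.1(b),
$$-\frac12\frac d{ds}\|y\|^2+\frac c{\epsilon^2}\|y^\perp\|_\sharp^2\le\frac C\epsilon\|y\|_\sharp\|y^\perp\|_\sharp+C\|y^\perp\|_\sharp+C\epsilon^\gamma\|y\|_\sharp.$$
Since $\|y\|_\sharp\le\|y^\perp\|_\sharp+C\|y\|$, Gronwall's lemma gives
$$\sup_s\|y\|^2+\epsilon^{-2}\int_0^t\|y^\perp\|_\sharp^2\,ds\le C\epsilon^{2\gamma}.\tag{7.1}$$
With the weight $M^a$, Lemma 7.1 gives, for small $\epsilon$,
$$-\frac d{ds}\|y\|_a^2+\frac c{\epsilon^2}\|y\|_{a,\sharp}^2\le\frac C{\epsilon^2}\|y\|^2+C\epsilon^2.$$
Together with (7.1), this yields
$$\sup_s\|y\|_a^2+\int_0^t\|y\|_{a,\sharp}^2\,ds\le C\epsilon^{2\gamma}.\tag{7.2}$$
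Interpolate between the weights $M$ and $M^a$, giving the first the exponent $(1/2-a)/(1-a)$. Since $a/(1-a)\le\gamma$, we get
$$\epsilon^{-1}\int_0^t\|y^\perp\|_{1/2,\sharp}^2\,ds\le C\epsilon^{2\gamma-a/(1-a)}\le C\epsilon^\gamma.\tag{7.3}$$

Assumption 1 implies
$$|G^\epsilon-1|M\le C\epsilon M^{1/2},\qquad|G^\epsilon G^\epsilon_*-1|MM_*\le C\epsilon(MM_*)^{1/2}.$$
Moreover, $\epsilon^{-1}\overline\nabla\varphi^\epsilon=\overline\nabla\varphi_1+\epsilon^{-1}\overline\nabla y^\perp$, and $(\sqrt z-1)^2\le|z-1|$. Subtract (2.7) from (2.5) and use the isometry for Wiener integrals:
$$\mathbb E|\zeta_t^\epsilon(\varphi)-\zeta_t(\varphi)|^2\le C\epsilon+C\|y(0)\|_a^2+C\int_0^t\Big(\epsilon^{-2}\|y^\perp\|_\sharp^2+\epsilon^{-1}\|y^\perp\|_{1/2,\sharp}^2\Big)ds.$$
By (7.1)–(7.3), the right-hand side is at most $C\epsilon^\gamma$. ∎
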